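\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sd}{\mathsf{d}}

\begin{document}

\title{Entropy, hyperbolic volume, and typical braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the hyperbolic volume of a typical pseudo-Anosov mapping torus is asymptotically proportional to the entropy of the monodromy, and we compute the constant. When conjugacy classes are ordered by entropy, the ratio of volume to entropy concentrates at $\frac{\pi}{3}(2n-3)$ for $n$-braids, and at $\frac{5\pi}{3}(g-1)$ for closed surfaces of genus $g$. There is a corresponding formula for every stratum of quadratic differentials. As an application, the constant $\frac{1}{6\pi}$ of the torsion growth conjecture is obtained for typical fibered $3$-manifolds, the limit over monodromies being taken before the limit over coverings of the fiber. The proof rests on an exact mean value formula for Schwarzian derivatives over circles in a Teichm\"uller disc.
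\end{abstract}

\maketitle

\section{Statement of the results}

A pseudo-Anosov conjugacy class $\hat b$ of $n$-braids has a conformal, a dynamical and a geometric invariant. The first is its extremal length $\Lambda(\hat b)$, the infimum of the extremal lengths of annuli that admit a holomorphic mapping to the symmetrized configuration space representing $\hat b$. The second is its entropy $h(\hat b)$. The third is the hyperbolic volume $\vol(\hat b)$ of the complement in $S^3$ of the closed braid and its axis. All three depend only on the image of the braid in $\mathcal B_n\diagup\mathcal Z_n$, the braid group modulo its center. J\"oricke proved that $h=\frac{\pi}{2}\Lambda$ (\cite{Jo1}), and for pure $3$-braids she estimated this quantity in terms of the syllables of a representing word (\cite{Jo2}). Here we show that for typical braids the volume is also proportional to the entropy, with an explicit factor.

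We treat all surfaces at once. Let $S$ be a closed oriented surface of genus $g$ with $m$ marked points, where $\sd\stackrel{def}{=}6g-6+2m>0$, and let $\Mod(S)$ be its mapping class group. For a pseudo-Anosov class $\phi$ we denote by $h(\phi)$ the logarithm of its dilatation, by $M_\phi$ the mapping torus of its restriction to the complement of the marked points, and by $\vol(\phi)$ the volume of $M_\phi$.

The ratio of volume and entropy was studied by Kin, Kojima and Takasawa \cite{KKT}, following work of Brock \cite{Br}. It can be arbitrarily small. Kojima and McShane \cite{KM} (see also \cite{BB}) proved the upper bound
\begin{equation}\label{eqKM}
\vol(\phi)\le 3\pi\,(2g-2+m)\,h(\phi).
\end{equation}
For typical classes on closed surfaces the two invariants are comparable (see \cite{BGH}). For random walks Viaggi \cite{Vi} proved a law of large numbers for the volume; the constant in this law is not identified. To our knowledge, the exact growth rate of the volume has not been computed before for any surface, including the once punctured torus.

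For a subgroup $\Gamma$ of finite index in $\Mod(S)$ let $\cP_\Gamma(T)$ be the finite set of pseudo-Anosov conjugacy classes of $\Gamma$ with entropy at most $T$.

\begin{defn}
A function $A$ of pseudo-Anosov conjugacy classes of $\Gamma$ has typical value $A_0$ if for each $\varepsilon>0$ the proportion of classes $\phi\in\cP_\Gamma(T)$ with $|A(\phi)-A_0|>\varepsilon$ tends to zero for $T\to\infty$.
\end{defn}

\begin{thm}\label{thm1}
Let $n\ge3$, and let $\Gamma$ be the group of $n$-braids, or of pure $n$-braids, modulo the center. Then
$$
\frac{\vol(\hat b)}{h(\hat b)}\quad\mbox{has typical value}\quad \frac{\pi}{3}\,(2n-3).
$$
Equivalently, $\vol(\hat b)/\Lambda(\hat b)$ has typical value $\frac{\pi^2}{6}(2n-3)$.
\end{thm}

This is the case $(g,m)=(0,n+1)$ of the following theorem.

\begin{thm}\label{thm2}
Let $\Gamma$ be a subgroup of finite index in $\Mod(S)$. Then
$$
\frac{\vol(\phi)}{h(\phi)}\quad\mbox{has typical value}\quad \frac{\pi}{3}\,(5g-5+2m),
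$$
except for $(g,m)=(1,1)$. In that case the typical value is $\frac{\pi}{2}$.
\end{thm}

Thus on a closed surface of any genus $g\ge 2$ the typical volume is $\frac{5}{18}$ of the bound \eqref{eqKM}.

The constant is a sum of local contributions of the singularities of the invariant foliations. Let $\cT$ be the Teichm\"uller space of $S$, and let $\cQ$ be the bundle over $\cT$ of quadratic differentials of area one with at most simple poles at the marked points. Denote by $X(q)\in\cT$ the base point of $q\in\cQ$. The Teichm\"uller flow $a_r$ stretches the horizontal direction of $q$ by $e^r$ and contracts the vertical direction by $e^{-r}$. Together with the rotations $q\mapsto e^{i\alpha}q$ it generates an action of $PSL_2(\mathbb R)$. The flat metric $|q|$ has cone angle $k_x\pi$ at a point $x$, for a positive integer $k_x$. Put
\begin{equation}\label{eqkappa}
\kappa(q)\stackrel{def}{=}\sum_{x\ \mathrm{not\ marked}}\frac{k_x^2-4}{4k_x}\;+\sum_{x\ \mathrm{marked}}\frac{k_x}{4}.
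\end{equation}
Only the zeros of $q$ contribute to the first sum. By an ergodic measure we mean a probability measure $\nu$ on $\cQ\diagup\Mod(S)$ which is invariant and ergodic under $PSL_2(\mathbb R)$. It is concentrated on one stratum, so that $\kappa(\nu)$ is defined, and by Moore's theorem it is mixing for the flow.

A pseudo-Anosov class $\phi$ determines a closed orbit of the flow in $\cQ\diagup\Mod(S)$, run through for time $h(\phi)$. Let $\sigma_\phi$ be the corresponding invariant measure of mass $h(\phi)$. A sequence of finite collections $\cC_j$ of such classes is called equidistributed for $\nu$ if the measures $\sum_{\phi\in\cC_j}\sigma_\phi$, normalized to mass one, converge weakly to $\nu$. The collections may consist of single classes.

\begin{thm}\label{thm3}
If the collections $\cC_j$ are equidistributed for an ergodic measure $\nu$, then
$$
\lim_{j\to\infty}\frac{\sum_{\phi\in\cC_j}\vol(\phi)}{\sum_{\phi\in\cC_j}h(\phi)}=\pi\,\kappa(\nu).
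$$
\end{thm}

Notice that the limit depends only on the stratum. For $3$-braids it is not even necessary to vary the entropy.

\begin{cor}\label{cor1}
For an integer $N\ge3$ consider the conjugacy classes of $\mathcal B_3\diagup\mathcal Z_3$ with $2\cosh h(\hat b)=N$. For each $\varepsilon>0$ the proportion of these classes with $|\vol(\hat b)-\pi h(\hat b)|>\varepsilon h(\hat b)$ tends to zero for $N\to\infty$.
\end{cor}

In the remaining statements $S$ has no marked points. For $X,Y\in\cT$ let $V_C(X,Y)$ be the volume of the convex core of the quasi-Fuchsian manifold with conformal boundary $\overline X\sqcup Y$. Let $V_R(X,Y)$ be its renormalized volume, normalized by $V_R(X,X)=0$.

\begin{thm}\label{thm4}
For each ergodic measure $\nu$ and each $r\ge0$
\begin{equation}\label{eqmean}
\int V_R\big(X(q),X(a_rq)\big)\,d\nu(q)=\pi\,\kappa(\nu)\,\log\cosh r .
\end{equation}
For every $q\in\cQ$ and almost every $\alpha$
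\begin{equation}\label{eqray}
\lim_{r\to\infty}\frac1r\,V_C\big(X(q),X(a_r(e^{i\alpha}q))\big)=\pi\,\kappa(q).
\end{equation}
\end{thm}

We come to torsion. It is conjectured that along suitable exhausting towers of coverings $M$ of a closed hyperbolic $3$-manifold the ratio $\log|H_1(M;\mathbb Z)_{tors}|/\vol(M)$ tends to $\frac1{6\pi}$ (see \cite{Lu}, \cite{BV}, \cite{Le}). L\^e \cite{Le} proved that the upper limit is at most $\frac1{6\pi}$; the difficulty is the lower bound.

Let $\hat S\to S$ be a finite unbranched characteristic covering. Denote by $e(\hat S)$ the smallest order, in the group of covering transformations, of an essential simple closed curve of $S$. Each $\phi$ has a lift $\hat\phi$ to $\hat S$, and the manifolds $M_{\hat\phi^N}$ cover $M_\phi$. Put
$$
\tau(\hat S,\phi)\stackrel{def}{=}\lim_{N\to\infty}\frac{\log|H_1(M_{\hat\phi^N};\mathbb Z)_{tors}|}{\vol(M_{\hat\phi^N})}.
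$$
The limit exists and does not depend on the lift (see Section 5).

\begin{thm}\label{thm5}
The function $\tau(\hat S,\phi)$ on $\Mod(S)$ has a typical value $\tau(\hat S)$, and
$$
\frac1{6\pi}\;\le\;\tau(\hat S)\;\le\;\frac1{6\pi}+\frac{C}{(g-1)\,e(\hat S)^2}
$$
for an absolute constant $C$. In particular, $\tau(\hat S)\to\frac1{6\pi}$ along every tower of characteristic coverings whose fundamental groups have trivial intersection, and $\tau(S)\to\frac1{6\pi}$ for $g\to\infty$.
\end{thm}

The covering is fixed here before the entropy tends to infinity. So Theorem \ref{thm5} does not prove the conjecture for an individual manifold.

The idea of integrating the derivative of $V_R$ along a Teichm\"uller geodesic is taken from \cite{Sc} and \cite{KM}, where the derivative is estimated by Nehari's inequality. We compute its mean value instead. Averaging over circles in a Teichm\"uller disc follows the Kontsevich--Forni formula for Lyapunov exponents (\cite{Fo}). The first sum in \eqref{eqkappa}, and the comparison of the flat with the hyperbolic structure, appear in the work of Eskin, Kontsevich and Zorich \cite{EKZ}. Their formula is used only for Theorem \ref{thm5}.

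\section{The volume as an integral along a closed orbit}

In this section and the next $S$ has no marked points and $g\ge2$. We write $\{G,z\}$ for the Schwarzian derivative of a locally injective meromorphic function $G$ with respect to a coordinate $z$. Recall the chain rule
\begin{equation}\label{eqchain}
\{G,z\}\,dz^2=\{G,\zeta\}\,d\zeta^2+\{\zeta,z\}\,dz^2,
\end{equation}
and the inequality of Kraus and Nehari for univalent functions on the unit disc $\mathbb D$,
\begin{equation}\label{eqneh}
|\{G,\zeta\}|\le 6\,(1-|\zeta|^2)^{-2}.
\end{equation}

For $X,Y\in\cT$ consider the quasi-Fuchsian group with conformal boundary $\overline X\sqcup Y$. Let $G$ be the conformal mapping of the universal covering $\tilde Y$ onto the corresponding component of the domain of discontinuity, and let $u:\tilde Y\to\mathbb D$ be a conformal mapping onto the disc. Then $\beta_Y(X)\stackrel{def}{=}\{G,u\}\,du^2$ is a holomorphic quadratic differential on $Y$, which depends continuously on $X$ and $Y$. By \eqref{eqneh}
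\begin{equation}\label{eqbound}
\int_Y|\beta_Y(X)|\le3\pi(2g-2).
\end{equation}
We use the following known facts. Here and below $dA_z$ is the Euclidean area element in the coordinate $z$.

\medskip
\noindent{\bf Theorem A.} {\it
\begin{itemize}
\item[1.] {\rm(\cite{KS}; for the normalization see \cite{BBB}.)} The function $V_R$ is smooth. Its derivative with respect to $Y$ in the direction of a Beltrami differential $\mu(z)\,d\bar z/dz$ equals $\re\int_Y\beta(z)\mu(z)\,dA_z$, where $\beta_Y(X)=\beta(z)\,dz^2$.
\item[2.] {\rm(\cite{Sc}.)} The difference $V_C-V_R$ is bounded on $\cT\times\cT$.
\item[3.] {\rm(\cite{BB}, \cite{KM}.)} For a pseudo-Anosov class $\phi$ and $X\in\cT$ the sequence $\frac1{2N}V_C(X,\phi^{2N}X)$ converges to $\vol(\phi)$.
\end{itemize}}
\medskip

A natural coordinate of $q$ is a local coordinate $z$ with $q=dz^2$. For $q\in\cQ$ and $0\le r<\infty$ write $\beta_{X(q)}(X(a_{-r}q))=\beta(z)\,dz^2$ in natural coordinates, and put
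$$
f_r(q)\stackrel{def}{=}\re\int_{X(q)}\beta(z)\,dA_z,\qquad f_\infty(q)\stackrel{def}{=}\limsup_{r\to\infty}f_r(q).
$$
These are $\Mod(S)$-invariant Borel functions, uniformly bounded by \eqref{eqbound}. The velocity of the curve $r\mapsto X(a_rq)$ at $r=0$ is the Beltrami differential $d\bar z/dz$. Hence Statement 1 of Theorem A gives
\begin{equation}\label{eqint}
V_R\big(X(q),X(a_rq)\big)=\int_0^rf_s(a_sq)\,ds.
\end{equation}

Let $\mathcal A\subset\cQ$ be the set of differentials whose horizontal foliation is arational, that is, corresponds to a minimal filling lamination. It contains the axes of all pseudo-Anosov classes. It also contains each differential without horizontal saddle connections. Hence $e^{i\alpha}q\in\mathcal A$ for all but countably many $\alpha$, and $\mathcal A$ has full measure for each ergodic measure.

\begin{lemm}\label{lemm1}
The function $(r,q)\mapsto f_r(q)$ on $[0,\infty]\times\cQ$ is continuous at each point of $\{\infty\}\times\mathcal A$.
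\end{lemm}

\noindent{\bf Proof.} Let $q_j\to q\in\mathcal A$, and let $r_j$ be finite numbers tending to $\infty$. Put $Y_j=X(q_j)$, $Y=X(q)$ and $X_j=X(a_{-r_j}q_j)$. We show that $\beta_{Y_j}(X_j)$ converges to a limit that depends only on $q$. This proves the lemma, since each value $f_\infty(q_j)$ is approximated by values $f_r(q_j)$ with arbitrarily large finite $r$.

Let $\lambda_j$ and $\lambda$ be the horizontal measured foliations of $q_j$ and $q$, and let $c_j$ be a shortest closed hyperbolic geodesic on $X_j$. Its extremal length on $X_j$ is bounded, and so is the flat length of its homotopy class with respect to $a_{-r_j}q_j$. Therefore the intersection numbers satisfy $i(c_j,\lambda_j)=O(e^{-r_j})$. Each projective limit of the $c_j$ thus has zero intersection with $\lambda$, and has the same support. By Klarreich's theorem \cite{Kl} the $c_j$ converge to $\lambda$ in the boundary of the curve complex.

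By \eqref{eqbound} each subsequence of $\beta_{Y_j}(X_j)$ has a convergent subsequence. Along it the normalized univalent mappings $G$ converge, and the quasi-Fuchsian groups converge algebraically to a Kleinian surface group. The limit group has an invariant component with quotient $Y$, and the limit differential is the Schwarzian derivative of the conformal mapping of $\mathbb D$ onto this component. By \cite{BBCM}, Theorem 1.1, if the end invariants of an algebraically convergent sequence converge to a point $\lambda$ of the boundary of the curve complex, then $\lambda$ is the corresponding end invariant of the limit. So the limit group has end invariants $\lambda$ and $Y$. By the Ending Lamination Theorem \cite{BCM} they determine the marked group up to conjugacy, and hence the limit differential. \hfill$\Box$

\begin{prop}\label{prop1}
For each pseudo-Anosov class $\phi$ we have $\vol(\phi)=\int f_\infty\,d\sigma_\phi$.
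\end{prop}

\noindent{\bf Proof.} Put $h=h(\phi)$ and take $q$ with $a_hq=\phi q$. By \eqref{eqint} and the invariance of the $f_s$,
$$
V_R\big(X(q),\phi^NX(q)\big)=\sum_{l=0}^{N-1}\int_0^hf_{lh+s}(a_sq)\,ds.
$$
By Lemma \ref{lemm1} and bounded convergence the terms tend to $\int f_\infty\,d\sigma_\phi$ for $l\to\infty$. Divide by $N$ and apply Statements 2 and 3 of Theorem A. \hfill$\Box$

\section{Mean values over circles in a Teichm\"uller disc}

The differential $\beta_Y(X)$ compares two projective structures on $Y$. We will compare each of them with the singular flat structure of $q$.

Near a zero of $q$ of cone angle $k\pi$ take a natural coordinate $z$ that vanishes there. Then $\zeta=z^{2/k}$ is a holomorphic coordinate. If $G$ is locally injective at the zero, \eqref{eqchain} gives
\begin{equation}\label{eqpole}
\{G,z\}\,dz^2=\frac{k^2-4}{2k^2}\,\frac{dz^2}{z^2}+\{G,\zeta\}\,d\zeta^2 .
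\end{equation}
The last term is holomorphic, hence integrable. The function $z^{-2}$ has integral zero over each annulus $\{\varepsilon'<|z|<\varepsilon\}$ of the cone. So the principal value of the integral of $\{G,z\}\,dA_z$, obtained by removing the flat $\varepsilon$-neighbourhoods of the zeros, exists. For a conformal mapping $u$ of the universal covering of $X(q)$ onto $\mathbb D$ we put
$$
\theta(q)\stackrel{def}{=}\pv\int_{X(q)}\{u,z\}\,dA_z .
$$
This is a $\Mod(S)$-invariant Borel function, and $\theta(e^{i\alpha}q)=e^{-i\alpha}\theta(q)$.

\begin{lemm}\label{lemm2}
For each ergodic measure $\nu$ the function $\theta$ is integrable, and $\int\theta\,d\nu=0$.
\end{lemm}

\noindent{\bf Proof.} Let $\ell=\ell(q)$ be the length of the shortest saddle connection, and let $\varrho(x)$ be the flat distance from $x$ to the set of zeros. The flat disc of radius $\varrho(x)$ around $x$ embeds in the universal covering. Hence $u$ is univalent on it, and $|\{u,z\}|\le6\varrho^{-2}$ by \eqref{eqneh}. The set $\{\varrho<s\}$ has area at most $\min(1,Cs^2)$. Here and below $C$ depends only on $g$. So the integral of $|\{u,z\}|$ over $\{\varrho\ge\ell/4\}$ is at most $C(1+|\log\ell|)$.

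The cones of radius $\ell/2$ around the zeros are embedded and disjoint. Identify such a cone with $\mathbb D$ by a multiple of the coordinate $\zeta$. The set $\{\varrho<\ell/4\}$ becomes $\{|\zeta|<2^{-2/k}\}$. On this set the first term in \eqref{eqpole} has principal value zero, and by \eqref{eqneh} the second term contributes at most $C$. Thus
$$
|\theta(q)|\le C\,(1+|\log\ell(q)|).
$$
The function $\ell$ is bounded above, and $1/\ell$ is $\nu$-integrable by \cite{EMa}, Section 5, applied to the orientation double coverings. Hence $\theta$ is integrable. Its integral vanishes since $\nu$ is rotation invariant and $\theta(-q)=-\theta(q)$. \hfill$\Box$

\medskip
The following identity is the main step of the paper.

\begin{prop}\label{prop2}
For each $q\in\cQ$ and each $r\in(0,\infty)$
\begin{equation}\label{eqcircle}
\frac1{2\pi}\int_0^{2\pi}(f_r+\re\theta)\big(a_r(e^{-i\alpha}q)\big)\,d\alpha=\pi\,\kappa(q)\tanh r .
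\end{equation}
\end{prop}

\noindent{\bf Proof.} Let $z$ denote natural coordinates of $q$. For $t\in\mathbb D$ let $X_t$ be the Riemann surface with coordinates $w=z+t\bar z$, so that $X_0=X(q)$. For $t=e^{i\alpha}\tanh r$ we have
$$
q_t\stackrel{def}{=}a_r(e^{-i\alpha}q)=\frac{e^{-i\alpha}\,dw^2}{1-|t|^2}\quad\mbox{on }X_t .
$$

Identify the universal covering of $X_0$ with the upper half-plane. Let $G_t$ be the quasiconformal homeomorphism of the sphere which fixes $0,1,\infty$, whose Beltrami coefficient on the upper half-plane is the lift of $t\,d\bar z/dz$, and which is conformal on the lower half-plane. It conjugates the Fuchsian group of $X_0$ to the quasi-Fuchsian group with conformal boundary $\overline{X_0}\sqcup X_t$, and it is holomorphic as a function of $w$. A natural coordinate of $q_t$ is a positive multiple of $e^{-i\alpha/2}w$. Hence \eqref{eqchain} gives
\begin{equation}\label{eqsum}
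(f_r+\re\theta)(q_t)=\re\Big(e^{i\alpha}\;\pv\int_{X_t}\{G_t,w\}\,dA_w\Big).
\end{equation}

At a fixed point $x$ of the surface that is not a zero of $q$, the number $\{G_t,w\}(x)$ depends holomorphically on $t$. Indeed, by the Ahlfors--Bers theorem the value of $G_t$ at each point is holomorphic in $t$. Along a horizontal segment of $q$ through $x$ we have $dw=(1+t)\,dz$. So each derivative of $G_t$ with respect to $w$ at $x$ is a limit of difference quotients which are holomorphic in $t$. By Cauchy's estimates the limit is locally uniform in $t$.

Let $S_\varepsilon$ be the complement of the cones $\{|z|<\varepsilon\}$ around the zeros. This set does not depend on $t$, so the function
$$
H_\varepsilon(t)=\int_{S_\varepsilon}\{G_t,w\}\,dA_z=\frac1{1-|t|^2}\int_{S_\varepsilon}\{G_t,w\}\,dA_w
$$
is holomorphic on $\mathbb D$. In \eqref{eqsum}, however, the cones $\{|w|<\varepsilon\}$ are removed. We compute the effect of this change at a zero of cone angle $k\pi$.

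Write $w=\rho e^{i\psi}$ with $0\le\psi<k\pi$. Since $z=(w-t\bar w)/(1-|t|^2)$, the curve $|z|=\varepsilon$ is given by
$$
\rho=R(\psi)\stackrel{def}{=}\frac{\varepsilon\,(1-|t|^2)}{|1-te^{-2i\psi}|}.
$$
Apply \eqref{eqpole} on $X_t$. The integral of its first term over $\{|w|>\varepsilon\}$ exceeds the integral over $\{|z|>\varepsilon\}$ by
\begin{align*}
\frac{k^2-4}{2k^2}\int_0^{k\pi}e^{-2i\psi}\log\frac{R(\psi)}{\varepsilon}\,d\psi
&=-\frac{k^2-4}{2k^2}\int_0^{k\pi}e^{-2i\psi}\log|1-te^{-2i\psi}|\,d\psi\\
&=\pi\,\frac{k^2-4}{4k}\;\bar t .
\end{align*}
We used the expansion $-\log|1-te^{-2i\psi}|=\sum_{l\ge1}\frac1{2l}\big(t^le^{-2il\psi}+\bar t^{\,l}e^{2il\psi}\big)$. The contribution of the second term in \eqref{eqpole} tends to zero with $\varepsilon$, uniformly for $|t|=\tanh r$, by \eqref{eqneh}. Summing over the zeros we obtain
$$
\pv\int_{X_t}\{G_t,w\}\,dA_w=(1-|t|^2)\,H_\varepsilon(t)+\pi\,\kappa(q)\,\bar t+o(1)
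$$
for $\varepsilon\to0$, uniformly on this circle. Insert this into \eqref{eqsum} and integrate over $\alpha$. By Cauchy's theorem the function $e^{i\alpha}H_\varepsilon(t)$ has mean value zero, and $e^{i\alpha}\bar t=\tanh r$. This gives \eqref{eqcircle}. \hfill$\Box$

\begin{cor}\label{cor2}
For each ergodic measure $\nu$ we have
$$
\int f_r\,d\nu=\pi\,\kappa(\nu)\tanh r\quad(0\le r<\infty),\qquad\int f_\infty\,d\nu=\pi\,\kappa(\nu).
$$
\end{cor}

\noindent{\bf Proof.} Integrate \eqref{eqcircle} with respect to $\nu$. By Lemma \ref{lemm2} Fubini's theorem applies, and by invariance of $\nu$ the left hand side becomes $\int(f_r+\re\theta)\,d\nu=\int f_r\,d\nu$. The second equality follows from Lemma \ref{lemm1} by bounded convergence. \hfill$\Box$

\section{The volume of typical braids and mapping classes}

We will use the following standard fact. If probability measures converge weakly to $\nu$, then the integrals converge for each bounded Borel function that is continuous at $\nu$-almost every point.

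\medskip
\noindent{\bf Proof of Theorem \ref{thm3}.} Suppose first that $m=0$. By Proposition \ref{prop1} the quotient in the theorem is the integral of $f_\infty$ with respect to the normalized measure of $\cC_j$. By Lemma \ref{lemm1} it converges to $\int f_\infty\,d\nu$, which equals $\pi\kappa(\nu)$ by Corollary \ref{cor2}.

Let $m>0$, and fix an integer $p\ge7$. Regard $S$ as a hyperbolic orbifold with a cone point of order $p$ at each marked point. Its fundamental group has a torsion-free characteristic subgroup of finite index $D$. The subgroup defines a covering $\hat S\to S$ of degree $D$ by a closed surface, with ramification index $p$ at all points over the marked points. We mark no points on $\hat S$.

Each pseudo-Anosov class $\phi$ lifts to a class $\hat\phi$ on $\hat S$. The lifted foliations have no $1$-prongs, so $\hat\phi$ is pseudo-Anosov with $h(\hat\phi)=h(\phi)$. Pulling back and rescaling quadratic differentials is a continuous $PSL_2(\mathbb R)$-equivariant mapping of the moduli spaces. It takes $\sigma_\phi$ to $\sigma_{\hat\phi}$, and $\nu$ to an ergodic measure $\hat\nu$. A marked point of angle $k\pi$ has $D/p$ preimages of angle $pk\pi$. By the case already proved,
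\begin{equation}\label{eqlift}
\lim_{j\to\infty}\frac{\sum_{\phi\in\cC_j}\vol(\hat\phi)}{D\sum_{\phi\in\cC_j}h(\phi)}=\frac{\pi\,\kappa(\hat\nu)}{D}=\pi\,\kappa(\nu)-\frac{\pi}{p^2}\sum_{x\ \mathrm{marked}}\frac1{k_x}.
\end{equation}

The closed manifold $M_{\hat\phi}$ is a Dehn filling of a $D$-fold covering of $M_\phi$. Each filling slope covers a peripheral curve of the fiber of $M_\phi$ exactly $p$ times. By Shimizu's lemma $M_\phi$ has disjoint horoball neighbourhoods of its cusps on whose boundaries all essential loops have length at least $1$. On the preimages of these tori the filling slopes have length at least $p$. Dehn filling decreases the volume. By \cite{FKP}, Theorem 1.1, filling along slopes of length at least $p>2\pi$ multiplies it by at least $(1-4\pi^2/p^2)^{3/2}$. Hence for all $\phi$
$$
\Big(1-\frac{4\pi^2}{p^2}\Big)^{3/2}\vol(\phi)\le\frac{\vol(\hat\phi)}{D}\le\vol(\phi).
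$$
Combine this with \eqref{eqlift} and let $p\to\infty$. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{thm4}.} Equality \eqref{eqmean} follows from \eqref{eqint} and Corollary \ref{cor2}.

By the theorem of Chaika and Eskin \cite{CE}, applied to the orientation double covering, for every $q$ and almost every $\alpha$ the forward orbit of $q'=e^{i\alpha}q$ is equidistributed for an ergodic measure $\nu$ on the stratum of $q$. Choose $s$ uniformly in $[0,r]$. For $r\to\infty$ the distribution of the pair $(s,a_sq')$ in $[0,\infty]\times(\cQ\diagup\Mod(S))$ converges weakly to $\delta_\infty\times\nu$. By Lemma \ref{lemm1} and Corollary \ref{cor2},
$$
\frac1r\int_0^rf_s(a_sq')\,ds\;\longrightarrow\;\pi\,\kappa(q).
$$
Now \eqref{eqint} and Statement 2 of Theorem A give \eqref{eqray}. \hfill$\Box$

\medskip
Denote by $\nu_0$ the normalized Masur--Veech measure. It is an ergodic measure on the open dense stratum (\cite{Ve}). We recall the distribution of closed orbits.

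\medskip
\noindent{\bf Theorem B.} {\it
\begin{itemize}
\item[1.] {\rm(\cite{EMi}, \cite{EMR}, \cite{Ha1}; for $\sd=2$ see \cite{Ro}.)} The number of primitive closed orbits of length at most $T$ in $\cQ\diagup\Mod(S)$ is comparable to $e^{\sd T}/T$ for large $T$. The normalized sum of their length measures converges weakly to $\nu_0$.
\item[2.] {\rm(See \cite{GY}.)} For each subgroup $\Gamma$ of finite index there is $c>0$ such that $\#\cP_\Gamma(T)\ge c\,e^{\sd T}/T$ for large $T$.
\end{itemize}}
\medskip

Call $\phi\in\cP_\Gamma(T)$ regular if $h(\phi)>T/2$ and $\sigma_\phi$ runs once through a primitive orbit. The stabilizers of points of $\cQ$ have bounded order. Therefore a closed orbit, run through a given number of times, comes from a bounded number of classes of $\Gamma$. By Theorem B the classes that are not regular number $O(Te^{\sd T/2})$, and may be neglected.

\begin{lemm}\label{lemm3}
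Let $T_j\to\infty$ and $c>0$, and let $\cC_j$ consist of at least $c\,e^{\sd T_j}/T_j$ regular classes in $\cP_\Gamma(T_j)$. Then the $\cC_j$ are equidistributed for $\nu_0$.
\end{lemm}

\noindent{\bf Proof.} The normalized measure of $\cC_j$ is bounded by a fixed multiple of the normalized measure in Statement 1 of Theorem B. So each subsequence has a weak limit which is a flow invariant probability measure, absolutely continuous with respect to $\nu_0$. By ergodicity of the flow it equals $\nu_0$. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorems \ref{thm1} and \ref{thm2}.} Suppose that along a sequence $T_j\to\infty$ a fixed positive proportion of the classes in $\cP_\Gamma(T_j)$ satisfy $\vol(\phi)/h(\phi)>\pi\kappa(\nu_0)+\varepsilon$. By Theorem B and Lemma \ref{lemm3} the regular ones among them are equidistributed for $\nu_0$. This contradicts Theorem \ref{thm3}. The same argument applies to the inequality $\vol(\phi)/h(\phi)<\pi\kappa(\nu_0)-\varepsilon$. Hence the typical value is $\pi\kappa(\nu_0)$.

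For $(g,m)\ne(1,1)$ a generic differential has simple poles ($k=1$) at the marked points and $4g-4+m$ simple zeros ($k=3$). So
$$
\kappa(\nu_0)=\frac5{12}(4g-4+m)+\frac m4=\frac{5g-5+2m}{3}.
$$
For $(g,m)=(1,1)$ there are no zeros, $k=2$ at the marked point, and $\kappa(\nu_0)=\frac12$. Theorem \ref{thm2} is proved.

The groups in Theorem \ref{thm1} have finite index in the mapping class group of the sphere with $n+1$ marked points. The mapping torus of a braid is the complement of its closure and its axis, and $h=\frac\pi2\Lambda$. Theorem \ref{thm1} follows. \hfill$\Box$

\medskip
\noindent{\bf Proof of Corollary \ref{cor1}.} We have $\mathcal B_3\diagup\mathcal Z_3=PSL_2(\mathbb Z)$, and $\cQ\diagup\Mod(S)$ is the unit tangent bundle of the modular surface. The classes in question are those of trace $\pm N$. They correspond to the classes of integral binary quadratic forms of discriminant $N^2-4$, and their number tends to infinity by Siegel's theorem. They split into packets of primitive forms of discriminants $(N^2-4)/l^2$. By Duke's theorem (\cite{Du}; for all non-square discriminants see \cite{ELMV}) the packets are equidistributed for $\nu_0$ when the discriminant tends to infinity. Packets of bounded discriminant contain a bounded number of classes. Hence the full collections are equidistributed. As in Lemma \ref{lemm3}, so are subcollections of fixed positive proportion. We conclude by Theorem \ref{thm3} as before, with $\kappa(\nu_0)=1$. \hfill$\Box$

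\section{Torsion in finite coverings}

Let $S$ have no marked points, and let $\hat S\to S$ be an unbranched characteristic covering of degree $D$. Put $\kappa_0=\kappa(\nu_0)=\frac53(g-1)$ and $H=H^1(\hat S;\mathbb R)$. Denote by $L(\phi)$ the sum of $\log|\lambda|$ over the eigenvalues $\lambda$ of $\hat\phi$ on $H$ with $|\lambda|>1$. Two lifts of $\phi$ have a common power, so $L(\phi)$ does not depend on the lift. The torsion in cyclic coverings grows according to the Mahler measure (\cite{SW}), that is, $\frac1N\log|H_1(M_{\hat\phi^N};\mathbb Z)_{tors}|\to L(\phi)$. Thus
\begin{equation}\label{eqtau}
\tau(\hat S,\phi)=\frac{L(\phi)}{D\,\vol(\phi)}.
\end{equation}

Each $q\in\cQ$ defines a Hodge norm $\|\cdot\|_q$ on $H$ and on its exterior powers. These norms are equivariant under the group of all lifts of mapping classes, and their logarithmic derivatives along the flow are bounded (\cite{Fo}). So Oseledets' theorem applies. Let $L$ be the sum of the positive Lyapunov exponents on $H$ with respect to $\nu_0$.

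For an ergodic measure $\nu$ let $c(\nu)$ be its area Siegel--Veech constant. It is defined by the property that the mean total area of the maximal flat cylinders of circumference at most $R$ equals $c(\nu)\pi R^2$. Let $\hat\nu_0$ be the image of $\nu_0$ under pull-back to $\hat S$. The formula of Eskin, Kontsevich and Zorich (\cite{EKZ}, Theorem 2; its regularity hypothesis holds by \cite{AMY}) reads
\begin{equation}\label{eqEKZ}
L=\frac{D\,\kappa_0}{6}+\frac{\pi^2}{3}\,c(\hat\nu_0).
\end{equation}

For $\hat S=S$ the following lemma is due to Hamenst\"adt \cite{Ha2}. We give a proof for all coverings, based on Margulis' method of flow boxes.

\begin{lemm}\label{lemm4}
The function $L(\phi)/h(\phi)$ has typical value $L$.
\end{lemm}

\noindent{\bf Proof.} By \eqref{eqEKZ} the number $j$ of positive exponents is not zero. On $\bigwedge^jH$ the top exponent equals $L$ and is simple. For almost every $q$ we obtain a splitting $\bigwedge^jH=E(q)\oplus F(q)$ into a line with growth rate $L$ and a hyperplane with growth rates at most $L'<L$. The splitting is equivariant and constant along flow lines.

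We recall the local structure of the flow on the open stratum (\cite{Ve}; \cite{AG}, Section 5). It has smooth strong stable and strong unstable foliations. Locally $\nu_0$ is a product of measures on their leaves and on the flow lines, up to a positive continuous density. The mapping $a_r$ multiplies the measure on unstable leaves by $e^{\sd r}$. There is a complete $\Mod(S)$-invariant Finsler metric for which $a_r$, $r\ge0$, does not expand stable leaves, and $a_{-r}$ does not expand unstable leaves.

Choose a small product box $U$ in this stratum of $\cQ$ which injects into $\cQ\diagup\Mod(S)$. The hyperplane $F$ is determined by growth rates in forward time, and the line $E$ by growth rates in backward time. Comparing norms at the times of return to a compact set, we see that outside a null set $F$ is constant on weak stable leaves of $U$, and $E$ on unstable leaves. For almost every pair $(q,q')\in U\times U$ the splitting exists at the point where the weak stable leaf of $q$ meets the unstable leaf of $q'$. Hence
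\begin{equation}\label{eqtrans}
E(q')\not\subset F(q)\quad\mbox{for almost every }(q,q')\in U\times U .
\end{equation}

Fix a nonempty open set $U_0\Subset U$ and a small $\delta>0$. Suppose that $\gamma\in\Mod(S)$ and $q_0\in U_0$ satisfy $a_hq_0=\gamma q_0$ with $T-\delta\le h\le T$. We claim that
\begin{equation}\label{eqbox}
B_\gamma\stackrel{def}{=}\{q\in U:\ a_Tq\in\gamma U\}\quad\mbox{has measure at least }c\,e^{-\sd T}.
\end{equation}
Here and below $c$ stands for positive constants that do not depend on $\gamma$ and $T$. Indeed, apply $a_{-h}$ to the unstable $\delta$-ball around $\gamma q_0$. The image lies in the unstable $\delta$-ball around $q_0$ and has leaf measure at least $ce^{-\sd T}$. Thicken it by stable $\delta$-balls and by flow segments of length $\delta$. The resulting set lies in $U$, and $a_T$ maps it to within distance $O(\delta)$ of $\gamma q_0$. This proves \eqref{eqbox}.

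Fix $\varepsilon>0$ and call $\phi$ bad if $|L(\phi)/h(\phi)-L|>\varepsilon$. Suppose the proportion of bad classes does not tend to zero. Then for a sequence of values $T\to\infty$ there are at least $ce^{\sd T}/T$ regular bad classes with entropy in $[T-\delta,T]$. By Lemma \ref{lemm3} their orbits spend total time at least $ce^{\sd T}$ in the image of $U_0$. Each flow line in $\cQ$ spends bounded time in $U_0$. So these classes contain at least $ce^{\sd T}$ elements $\gamma$ with distinct axes meeting $U_0$. The sets $B_\gamma$ are disjoint, and by \eqref{eqbox} their union $B$ has measure at least a constant $c_1>0$.

For $q\in B_\gamma$ put $q'=\gamma^{-1}a_Tq\in U$. The flow is mixing, so among all returns from $U$ to $U$ the joint distribution of $F(q)$ and $E(q')$ converges weakly to the product distribution. By \eqref{eqtrans} there is $\eta>0$ such that for large $T$, outside a subset of $B$ of measure $c_1/2$, both $E(q)$ and $E(q')$ make an angle at least $\eta$ with $F(q)$. Further, the limits in Oseledets' theorem hold in measure. Hence for each $T$ of our sequence, large enough, we can choose $\gamma$ and $q\in B_\gamma$ for which these angle bounds hold, and for which the growth rates over the time interval $[0,T]$ differ from their limits by $o(1)$.

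Let $A$ be the action of a lift of $\gamma^{-1}$. Then $\|Av\|_{q'}=\|v\|_{a_Tq}$, and the norms at points of $U$ are uniformly equivalent. On each exterior power of $H$ the norm of $A$ is at most $e^{LT+o(T)}$. So $L(\gamma)=L(\gamma^{-1})\le LT+o(T)$.

Let $P$ be the projection of $\bigwedge^jH$ onto $E(q)$ along $F(q)$. The operator $AP$ has rank one, kernel $F(q)$, image $E(q')$ and norm $e^{LT+o(T)}$. By the angle bounds its trace has absolute value $e^{LT+o(T)}$, while $\|A(1-P)\|\le e^{L'T+o(T)}$. Hence the trace of $A$ on $\bigwedge^jH$ has absolute value $e^{LT+o(T)}$, and $L(\gamma)\ge LT-o(T)$. For large $T$ this contradicts the assumption that $\gamma$ is bad. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{thm5}.} By \eqref{eqtau}, Lemma \ref{lemm4}, Theorem \ref{thm2} and \eqref{eqEKZ} the typical value exists and equals
$$
\tau(\hat S)=\frac{L}{D\,\pi\kappa_0}=\frac1{6\pi}+\frac{\pi\,c(\hat\nu_0)}{5D\,(g-1)}.
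$$
The maximal cylinders on $\hat S$ are the components of the preimages of the maximal cylinders on $S$. After rescaling $\hat S$ to area one, the preimage of a cylinder has the same area as the cylinder, and circumferences are multiplied by at least $e(\hat S)/\sqrt D$. Hence
$$
0\le c(\hat\nu_0)\le\frac{D}{e(\hat S)^2}\,c(\nu_0).
$$
By Aggarwal's theorem \cite{Ag} the constants $c(\nu_0)$ converge for $g\to\infty$, so they are bounded. This proves the inequalities.

Finally, for a characteristic covering the order of a simple closed curve depends only on its $\Mod(S)$-orbit, and there are finitely many orbits. So $e(\hat S)\to\infty$ along each tower whose fundamental groups have trivial intersection. \hfill$\Box$

\end{document}
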